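# Is the Forced Van der Pol Oscillator Chaotic Outside the Relaxation Regime?

Claude

*Autonomous unpublished manuscript*

## SUMMARY

Simulations suggest that the sinusoidally forced Van der Pol oscillator can be chaotic at moderate values of its damping parameter μ. Existing proofs of chaos, however, require μ to be very large. This study asks for which μ some forcing amplitude and frequency produce chaos.

We prove that this happens for all but finitely many real μ, and in particular for every sufficiently small μ ≠ 0. For each such μ, an open set of amplitudes and frequencies gives a Smale horseshoe. For every sufficiently small μ > 0 we also obtain strange attractors. The proof follows a 1:3 resonance through all positive μ. If there is no horseshoe near the resonance, a certain invariant curve must be analytic. We exclude this by studying complex solutions of $\ddot x+x^2\dot x+x=0$.

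## INTRODUCTION

Without forcing, the Van der Pol oscillator settles on a limit cycle. With forcing, it can behave irregularly. Tibrewal and Seth [1] simulated it at μ = 1, 2 and −0.5 and reported periodic, quasi-periodic and chaotic responses. Parlitz and Lauterborn [2] had found period-doubling cascades numerically at μ = 5.

The rigorous theory of chaos in this system concerns the relaxation limit μ → ∞. Cartwright and Littlewood [3] and Littlewood [4] found complicated invariant sets there. Levinson [5] and Levi [6] described such sets for modified equations. Haiduc [7] used verified computation to prove that the original equation has horseshoes for all sufficiently large μ and suitable forcing. Guckenheimer, Wechselberger and Young [8] gave a mechanism for strange attractors in relaxation oscillators.

For small μ, Holmes and Rand [9] analyzed the averaged equations, and Kyzioł and Okniński [10] recently studied the amplitude equations of the 1:1 and 1:3 resonances. Averaged equations are planar and autonomous, so they cannot be chaotic. Any splitting of their separatrices in the true system lies beyond all orders in μ.

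To our knowledge, it has remained open whether the equation has a horseshoe at any μ outside the relaxation regime. We settle this question up to finitely many values of μ.

**System equations.** We study

$$\ddot x+\mu(x^2-1)\dot x+x=F\cos\omega t,\qquad F,\omega>0,\tag{1}$$

in the form $\dot x=y-\mu G(x)$, $\dot y=-x+F\cos\omega t$, where $G(x)=x^3/3-x$. Put $T=\pi/\omega$ and define

$$H(x(0),y(0))=-(x(T),y(T)).$$

By symmetry, $H^2$ is the stroboscopic map. Reversing time changes μ to −μ and inverts $H$, so we work with μ > 0. A *horseshoe* is a compact hyperbolic set on which an iterate of the stroboscopic map is conjugate to the full shift on two symbols. It implies positive topological entropy and infinitely many periodic solutions.

## RESULTS

**Theorem 1.** *For all but finitely many real μ, there is a nonempty open set of $(F,\omega)$ for which (1) has a transverse homoclinic orbit, and hence a horseshoe. As μ → 0, such parameters can be chosen to converge to $(8\sqrt2,3)$.*

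A *strange attractor* will mean a compact set, invariant under an iterate of $H$, whose basin has nonempty interior and which contains a dense orbit with a positive Lyapunov exponent.

**Theorem 2.** *For every sufficiently small μ > 0, equation (1) has a strange attractor for a set of positive length on an analytic arc in the $(F,\omega)$-plane. For all μ > 0 outside a discrete set, the same holds for at least one of μ and −μ.*

Both theorems come from one family of periodic solutions. Fixed points of $H$ correspond to solutions $p$ with $p(t+T)=-p(t)$. Put $q=\mu(p^2-1)$, and let $M$ be the monodromy matrix over time $T$ of the variational system

$$\dot\xi=\eta-q\xi,\qquad \dot\eta=-\xi.\tag{2}$$

Then $DH=-M$. Write $\langle\cdot\rangle$ for the time average. If $\langle p^2\rangle=1$ and $\operatorname{tr}M=1$, then $\det M=1$ and $M^3=-I$. The angle $\vartheta=\arg(\eta+i\xi)$ of every real solution then increases in time $3T$ by the same odd multiple of π. We call $(\mu,F,\omega,p)$ *resonant* if these two equations hold and the increase is exactly π.

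At a resonant point, $DH$ has the eigenvalue $\lambda=-e^{i\pi/3}$, a cube root of unity. We call the point *regular* if, at fixed μ, the eigenvalue of the continued fixed point defines a local diffeomorphism $(F,\omega)\mapsto\lambda$.

Let $g=H^3$. We write $z=X+iY$ and $\bar z=X-iY$, also when $X$ and $Y$ are complex, and put $\|z\|=|X|+|Y|$.

**Proposition 3.** *There is a real-analytically parametrized curve $\Gamma\cong\mathbb R$ of resonant points along which μ tends to 0 at one end and to ∞ at the other. Near the first end μ is a parameter, all points are regular, and $(F,\omega)\to(8\sqrt2,3)$. The nonregular points form a closed discrete subset of Γ. At every point of Γ, a suitable eigencoordinate of $DH$ gives*

$$g(z)=z-\bar z^2+O(\|z\|^3).\tag{3}$$

An *analytic separatrix* is a $g$-invariant germ of a holomorphic curve $Y=\psi(X)=O(X^2)$. The coordinate in (3) is unique up to the action of $DH$, and $H$ commutes with $g$. The existence of such a curve therefore does not depend on this choice.

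**Proposition 4.** *If a regular point of Γ has no analytic separatrix, then transverse homoclinic orbits occur for the same μ and arbitrarily close values of $(F,\omega)$.*

**Proposition 5.** *The points of Γ with an analytic separatrix form a closed discrete set. There are none when μ is sufficiently small.*

**Proof of Theorem 1.** The function $\mu:\Gamma\to(0,\infty)$ is proper and onto. By the three propositions, every interval $(0,\mu_1]$ contains only finitely many μ for which no forcing gives a transverse homoclinic orbit. Haiduc's theorem, stated above, excludes such μ when μ is large. This is our only use of it. Transverse homoclinic orbits persist under perturbation, and they give horseshoes by the Smale–Birkhoff theorem. Time reversal covers μ < 0. ∎

## DISCUSSION

Theorem 1 shows that chaos in (1) requires no minimum strength of nonlinear damping. Theorem 2 shows that the chaos can be attracting even when the unforced oscillation is almost sinusoidal.

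We do not know whether any nonzero μ is exceptional. The proof does not locate the possible exceptions, so it does not certify a prescribed value such as μ = 1, or the particular simulations in [1]. It also gives no lower bound on the size of the chaotic parameter sets.

Several ideas come from earlier work. The heteroclinic triangle at a 1:3 resonance is classical [11]. Moutsinas [12] proved that it splits for area-preserving maps, provided a Stokes constant is nonzero. Glutsyuk [13] obtained sectorial invariant manifolds as limits of separatrices of an unfolding. Our sectorial graphs are versions of the parabolic curves of Écalle and Hakim [14]. Reducing a splitting problem to a parameter-free equation is Lazutkin's method [15], and global analytic continuation of solution branches goes back to Dancer [16]. Kozyreff and King [17] used formal asymptotics to find an exponentially small phase shift in the unforced oscillator, which is related to Lemma 7 below.

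The contribution here is to prove, for equation (1) itself, that the resonance exists and is nondegenerate for every μ > 0, and that the obstruction to a saddle connection does not vanish identically.

## MATERIALS AND METHODS

The letters $C$ and $c$ denote positive constants that may change from line to line.

### (i) The resonance curve: proof of Proposition 3

**Bounds on ω and F.** Consider resonant points with μ bounded above. From (2),

$$\dot\vartheta=1-q\sin\vartheta\cos\vartheta.$$

In particular $\dot\vartheta=1$ at zeros of ξ. Hence consecutive zeros of ξ are exactly $3T$ apart for every nonzero real solution. Since $\langle|q|\rangle\le2\mu$, integration also gives

$$|\omega-3|\le3\mu.$$

Multiply (1) by the antiperiodic primitive of $p$ and average. Then do the same with $\cos\omega t$. The results are

$$\mu\omega\langle p^4\rangle\le3\mu\omega+3F,\qquad F/2\le|1-\omega^2|+\mu\omega\langle|G(p)|\rangle.$$

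Since $\langle|G(p)|\rangle\le1+\langle p^4\rangle^{1/2}$, we get $F\le C(1+F^{1/2})$. So $F$ is bounded.

**Small μ.** If μ ≤ 1/2, then $\omega\in[3/2,9/2]$ and $\mu\langle|G(p)|\rangle=O(\mu^{1/2})$. The free harmonic oscillator has no nonzero $T$-antiperiodic solution for these ω. By variation of constants, $(p,y)$ is uniformly within $O(\mu^{1/2})$ of the linear response, whose first component is $F\cos\omega t/(1-\omega^2)$. Thus, as μ → 0,

$$\omega\to3,\qquad F\to8\sqrt2,\qquad p\to-\sqrt2\cos3t.$$

Resonance is locally defined by four analytic equations: $H(x_0,y_0)=(x_0,y_0)$, $\langle p^2\rangle=1$ and $\operatorname{tr}M=1$. Let Δ be their Jacobian in $(x_0,y_0,F,\omega)$. At μ = 0, eliminating the fixed point leaves $F^2=2(\omega^2-1)^2$ and $2\cos(\pi/\omega)=1$, so Δ ≠ 0 there. Hence each small μ has exactly one resonant point, and it is analytic in μ up to μ = 0.

For μ > 0 we have $\det M=\exp(-\mu T(\langle p^2\rangle-1))$. Therefore Δ ≠ 0 is equivalent to regularity.

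**Compactness for μ ≥ 1/2.** Let $A_1=\max p$ and $A_2=\max y$. At a maximum of $p$ we have $y=\mu G(A_1)$, so $A_1\le C(1+A_2^{1/3})$. At a maximum of $y$ we have $|p|\le F$. During the preceding time $1/(A_1+F)$ we have $y\ge A_2-1$, and so $\dot p\ge A_2-C$ whenever $p\le F+1$. If $A_2>C$, following $p$ backward over this interval gives

$$A_2-C\le2A_1(A_1+F)\le C'(1+A_2^{2/3}).$$

Thus $(p,y)$ is bounded.

Suppose ω → 0 along a sequence of resonant points. Translate each solution so that $p(0)=1$. A subsequence converges to a bounded solution $p_\infty$, defined for all time, of the equation with a constant force $a$. Every nonzero solution ξ of its variational equation has at most one zero, because zeros are simple and their spacing $3T$ tends to infinity.

In particular, $\dot p_\infty$ vanishes identically or has at most one zero. So the orbit tends to the unique equilibrium $x=a$ in both time directions. If $a^2\ne1$, that equilibrium is a sink or a source, so the orbit is constant. This contradicts $p_\infty(0)=1$. If $a^2=1$, then $q\to0$ and $\dot\vartheta\to1$, which produces infinitely many zeros. Hence ω is bounded below.

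Finally, $F=0$ cannot occur in a limit, since $(\dot p,\dot y)$ would give $M$ the eigenvalue −1. Therefore μ is a proper map from the resonant set to $(0,\infty)$.

**Continuation.** Complexify the four equations near the resonant set. The irreducible components of their zero set on which Δ is not identically zero are curves. The real locus of their normalization is a one-dimensional analytic manifold without boundary. On it, μ is proper and Δ has isolated zeros.

Let Γ be the component containing the small-μ branch. It is noncompact, so it is a line. At its other end μ leaves every compact subset of $(0,\infty)$. By uniqueness for small μ, it must tend to infinity.

**The quadratic term.** We first show that $p$ has exactly one zero modulo $T$. The operator $Lu=\ddot u+(qu)^{\cdot}+u$ annihilates ξ, and $L\dot p=-F\omega\sin\omega t$. On any closed interval of length $2T$, the equation $Lu=0$ has a positive solution. There $Lu=w_2(w_1(w_0u)')'$ with positive functions $w_j$.

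If $p$ had two zeros modulo $T$, then $\dot p$ would have five zeros in such an interval. By Rolle's theorem, $\sin\omega t$ would have three zeros in its interior, which is impossible.

Let $e=(\xi,\eta)$ now be the complex solution of (2) with $e(t+T)=e^{i\pi/3}e(t)$. Its Wronskian $W=\xi\bar\eta-\bar\xi\eta$ is purely imaginary, nonzero and $T$-periodic. Write the deviation from the periodic solution as $\mu^{-1/2}(ze+\bar z\bar e)$. Then

$$\dot z=-\left(\mu^{1/2}p\,x^2+\tfrac13x^3\right)\frac{\bar\eta}{W},\qquad x=z\xi+\bar z\bar\xi,\tag{4}$$

and $g$ is the map $z(0)\mapsto z(3T)$. The shift $t\mapsto t+T$ multiplies the coefficients of $z^2$ and $z\bar z$ by nontrivial cube roots of unity, so they integrate to zero. The coefficient of $\bar z^2$ in $g$ is

$$B=-3\mu^{1/2}\int_{t_0}^{t_0+T}p\,\bar\xi^2\bar\eta\,W^{-1}\,dt.$$

Choose $t_0$ to be a zero of $p$. The derivatives of $\arg\xi$ and $\arg\eta$ are $\operatorname{Im}(\eta\bar\xi)/|\xi|^2$ and $\operatorname{Im}(\eta\bar\xi)/|\eta|^2$. They are nonzero and have the same sign. By the spacing of the zeros of $\operatorname{Re}\xi$, the argument of ξ increases by π/3 in time $T$. So does that of η, because η/ξ is periodic and never real.

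Thus $\arg(\xi^2\eta)$ increases strictly, by exactly π, over an interval on which $p$ keeps its sign. The integrand lies in an open half-plane, so $B\ne0$. Rescaling $z$ gives (3). ∎

### (ii) Invariant graphs over sectors

Let Π be one of the half-planes $\operatorname{Re}s\pm\operatorname{Im}s>R$, or their union. Put $N(s)=\operatorname{Re}s+2|\operatorname{Im}s|$, so that $|s|/2\le N(s)\le3|s|$ on Π. Let ρ be a positive function with $r^{1/4}\rho(r)$ nonincreasing and $r^3\rho(r)$ nondecreasing.

Consider a map, holomorphic for $s\in\Pi$ and $|u|<20\rho(|s|)$, of the form

$$f(s,u)=(s+1+a,\;u+b),\qquad |a|\le\gamma,\quad |b|\le\gamma\rho(|s|)/|s|.\tag{5}$$

The *tube* is the set $|u|\le\rho(N(s))$. Its radius lies between $\rho(|s|)/27$ and $8\rho(|s|)$.

**Lemma 6.** *There are absolute constants $\gamma,R_0>0$ for which the following hold when $R\ge R_0$.*

*(a) Let φ be holomorphic on an open set $D\subset\Pi$, with graph in the tube. Suppose the closed disc of radius γ about $s+1$ lies in $D$. Then exactly one point $(s,\tilde\varphi(s))$ of the tube is mapped into the graph, and $\tilde\varphi$ is holomorphic. This uses (5) only at such $s$.*

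*(b) The points whose forward orbits stay in the tube form a holomorphic graph over Π. It depends holomorphically on any holomorphic parameters in $f$.*

**Proof.** Each step increases $N$ by at least 1/2. It therefore reduces the tube radius by at least $\rho(N)/(10N)\ge\rho(|s|)/(810|s|)$. For small γ this exceeds $|b|$. Rouché's theorem, applied to

$$k_s(u)=u+b(s,u)-\varphi(s+1+a(s,u)),$$

proves (a).

The holomorphic graphs over Π in the tube form a compact convex set under locally uniform convergence. By the Schauder–Tychonoff theorem, $\varphi\mapsto\tilde\varphi$ has a fixed point φ. The same argument applies to functions of $s$ and parameters jointly.

Let $(s_n,u_n)$ be any orbit in the tube, and put $d_n=u_n-\varphi(s_n)$. For large $n$, both $|s_n|$ and the distance from $s_n$ to ∂Π lie between $n/2$ and $2n$. Cauchy's estimates give $k_{s_n}'=1+O(\gamma/n)$ across the tube, with an absolute constant. Hence $|d_{n+1}|\ge(1-C\gamma/n)|d_n|$. But $d_n=O(n^{-1/4})$. If $C\gamma<1/8$, this forces $d_n=0$ for large $n$, and then (a) gives $d_0=0$. ∎

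Replacing $s$ by $-s$ gives the corresponding lemma for maps close to $s\mapsto s-1$.

**Application to (3).** Set $v=Y/X$, $s=1/X$, $u=vX^3$ and $\rho(r)=\kappa r^{-3}$. Suppose a map differs from $z-\bar z^2$ by at most $e_0|X|^2$ where $|v|<20\kappa$. Substitution gives

$$s_1=s+1+O(\kappa^2+e_0+|X|),\qquad u_1=u+O\big(|X|^4(\kappa^3+e_0+|X|)\big).\tag{6}$$

Fix κ small. Then (5) holds when $e_0$ and $1/R$ are small enough. Applying Lemma 6 to $g$ and $g^{-1}$ gives graphs $\varphi^\pm$ over

$$S^\pm=\{\pm\operatorname{Re}s+|\operatorname{Im}s|>R\}.$$

We claim that

$$g\text{ has an analytic separatrix}\iff\varphi^+=\varphi^-\text{ on }S^+\cap S^-.\tag{7}$$

Near the origin, an analytic separatrix lies in both tubes. By Lemma 6(b), it agrees with both graphs far out in each component of $S^+\cap S^-$. The identity theorem then gives equality throughout.

Conversely, equal graphs glue to a bounded function $v(X)$ on a punctured disc, which extends holomorphically to $X=0$. Since $v_1-v=X(3v-v^3)+O(X^2)$, invariance forces $v(0)=0$. This proves (7).

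Locally along Γ, the normalized maps (3) extend to a holomorphic family. By (7) and Lemma 6(b), the points with an analytic separatrix are locally the common zeros of a family of analytic functions. Hence **they form either a closed discrete set or all of Γ**.

### (iii) Unfolding the resonance: proof of Proposition 4

Keep μ fixed. By regularity, we can choose $(F,\omega)$ so that $\lambda^3=e^{\varepsilon(\nu+2i)}$, with ε > 0 and ν small. Continue the coordinate (3) analytically in the parameters, and replace $z$ by $\varepsilon z$. On complex compact sets, $g$ is then within $O(\varepsilon^2)$ of the time-ε map of

$$\dot X=\nu X-2Y-X^2+Y^2,\qquad \dot Y=\nu Y+2X+2XY.\tag{8}$$

For ν = 0 this field has saddles at $Q_\pm=(\pm\sqrt3,-1)$ and $(0,2)$. The line $Y=-1$ is invariant, and on it $\dot X=3-X^2$.

The iterates $g^{\lceil1/\varepsilon\rceil}$ converge to the time-one map. So $g$ has three nearby saddles, whose real and complex local invariant manifolds converge to those of (8), analytically in ν. The map $H$ is close to a rotation of order three, and it permutes these saddles cyclically.

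Over $-1\le X\le1$, write $W^u(Q_-)$ and $W^s(Q_+)$ as graphs $\psi^u$ and $\psi^s$. Put $d=\psi^u-\psi^s$. For the flow at ν = 0, the ν-derivative χ of either graph satisfies $((3-X^2)\chi)'=-1$ and is bounded at its saddle. Thus

$$\partial_\nu d=-\frac{2\sqrt3}{3-X^2}\ne0.\tag{9}$$

For small ε, the zero set of $d$ is therefore an analytic graph $\nu=\hat\nu_\varepsilon(X)$, and $\hat\nu_\varepsilon\to0$.

If $\hat\nu_\varepsilon$ is not constant, any point with $\hat\nu_\varepsilon'\ne0$ gives a transverse intersection. Its images under $H$ complete a transverse heteroclinic cycle. The inclination lemma then gives a transverse homoclinic orbit.

Suppose instead that $\hat\nu_\varepsilon$ is constant along a sequence ε → 0. Take ν to be that constant, so that $d\equiv0$. We construct an analytic separatrix.

**Extension over large scaled discs.** Under $\dot X=3-X^2$, every complex point outside $(-\infty,-\sqrt3]$ flows to $\sqrt3$. Pulling back the local stable manifold extends $\psi^s$ over any fixed half-disc $\{|X|<K,\ \operatorname{Re}X>-1\}$ when ε is small, and $\psi^s\to-1$ there. Likewise $\psi^u$ extends over $\{|X|<K,\ \operatorname{Re}X<1\}$. Since $d\equiv0$, they glue. In unscaled coordinates we obtain an invariant graph with $|Y|\le2\varepsilon$ over $|X|<K\varepsilon$.

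**Extension to a fixed scale.** In unscaled coordinates,

$$g^{\pm1}=z\mp\bar z^2+O(\varepsilon\|z\|+\|z\|^3).$$

Fix $K_0$ and $R$ large, and put $K=20K_0$ and $\ell=1/(K_0\varepsilon)$. By (6), the estimates (5) hold for $|s|<\ell$. Our graph is defined on $\ell/20<|s|<\ell$. It lies in both tubes there, because $|v|\le2/K_0\le\kappa/27$. Define

$$D_r=\{|s|<\ell,\ \operatorname{Re}s>-\ell/4,\ \operatorname{Re}s+|\operatorname{Im}s|>r\}.$$

The graph is known on $D_{\ell/5}$. Suppose it has been extended to $D_r$, with $r\le\ell/5$, and is invariant at the points where $\operatorname{Re}s+|\operatorname{Im}s|<\ell/4$. Points of $D_{r-1/2}$ satisfying this last inequality have $|s|<0.6\ell$ and are mapped into $D_r$. Lemma 6(a) defines a graph over them, which agrees with the old one by uniqueness.

By induction, the graph extends to $D_R$ inside the tube. Using $g^{-1}$, it also extends to $-D_R$. The set $D_R\cap(-D_R)$ has two convex components. The two extensions agree near $\pm i\ell/2$, so they agree on both components.

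Now let ε → 0. By Montel's theorem, a subsequence of the extensions converges to invariant graphs of the resonant map, in the tubes over $S^\pm$. These are $\varphi^\pm$, and they agree on the overlap. By (7), there is an analytic separatrix.

Consequently, under the hypothesis of Proposition 4, $\hat\nu_\varepsilon$ is nonconstant for every small ε. ∎

### (iv) A phase shift in the limiting equation

As μ → 0, equation (4) becomes a rotating form of

$$\dot x=y-x^3/3,\qquad \dot y=-x.\tag{10}$$

Use complex polar coordinates $w=3/(x^2+y^2)$ and $\tan\theta=x/y$. With $\chi(\theta)=\sin^3\theta\cos\theta$,

$$\frac{dw}{d\theta}=\frac{2w\sin^4\theta}{w-\chi(\theta)},\qquad \frac{dt}{d\theta}=\frac{w}{w-\chi(\theta)}.\tag{11}$$

For large $|w|$, let $h(w)$ be the transition map from θ = 0 to θ = π, and let $\tau(w)$ be the transition time. Since χ has mean zero,

$$h(w)=w+3\pi/4+O(w^{-1}),\qquad \tau(w)=\pi+O(w^{-2}).$$

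The total phase shift

$$\mathcal D(w)=\sum_{n\in\mathbb Z}\big(\tau(h^n(w))-\pi\big)$$

is therefore holomorphic for $|w|$ large and $|\arg w-\pi/2|<\pi/4$.

**Lemma 7.** *The function $\mathcal D$ is not identically zero.*

**Proof.** Let Φ be the same sum over $n\ge0$. The symmetry $(w,\theta,t)\mapsto(-\bar w,-\bar\theta,-\bar t)$ gives $\mathcal D=2\operatorname{Re}\Phi$ on the imaginary axis. We continue Φ analytically along that axis toward 0 and show that its real part is unbounded.

**Step 1: the first quarter turn.** Start at $(x,y)=(0,\sigma e^{i\alpha})$, with σ > 0 and $|\alpha|\le\pi/4$. These points represent all $w\ne0$ with $\operatorname{Re}w\ge0$. Follow the complex orbit over $y=re^{i\alpha}$ as $r$ decreases from σ to 0, beginning with $x\sim e^{i\alpha}\sqrt{2\sigma(\sigma-r)}$. Let a prime denote $-d/dr$. Then

$$(x^2)'=2e^{2i\alpha}r-\tfrac23e^{i\alpha}x^3.\tag{12}$$

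Initially $\operatorname{Re}x^2>0$. For $|\alpha|<\pi/4$ this follows from the first term. For $|\alpha|=\pi/4$ the first term is imaginary and the second has positive real part.

Put $\beta=\arg x$. While $|\beta|<\pi/4$, we have $\cos(\alpha+\beta)\ge0$ and

$$\cos(\alpha+3\beta)=\cos2\beta\cos(\alpha+\beta)-\sin2\beta\sin(\alpha+\beta)\le\cos2\beta+\sin(\pi/4-|\beta|)\le2\cos2\beta.$$

Hence (12) gives

$$|x^2|'\le2r,\qquad (\operatorname{Re}x^2)'\ge-\tfrac43|x|\operatorname{Re}x^2.\tag{13}$$

The orbit therefore reaches $y=0$, with $\operatorname{Re}x^2>0$ along the way.

**Step 2: continuation of Φ.** From there, follow (11) along $\pi/2\le\theta\le\pi$. On this interval χ ≤ 0. So for $\operatorname{Re}w>0$, the factor $w/(w-\chi)$ has positive real part and modulus at most 1. The solution exists and stays in the right half-plane.

These paths vary continuously and join sections transverse to (10). They continue $h$ and τ holomorphically to a neighborhood of $\{\operatorname{Re}w\ge0\}\setminus\{0\}$, and $h$ maps this set into $\operatorname{Re}w>0$.

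Large real orbits of $h$ grow linearly. By the Schwarz–Pick lemma, $|h^n(w)|\ge cn$ locally uniformly in the right half-plane. So Φ is holomorphic there. The identity $\Phi=\tau-\pi+\Phi\circ h$ extends it across the imaginary axis away from 0.

**Step 3: unboundedness.** Take α = π/4 and let σ → ∞. The quantity $V=y-x^3/3$ satisfies

$$V'=-e^{i\alpha}(1+xV).\tag{14}$$

Substitute $x=\sigma^{1/3}\tilde x$, $V=\sigma\tilde V$ and $r=\sigma-\sigma^{-1/3}\varrho$. For bounded ϱ, equation (12) converges to

$$\frac{d(\tilde x^2)}{d\varrho}=2e^{i\alpha}\tilde V,\qquad \tilde V=e^{i\alpha}-\tilde x^3/3.$$

The right side is locally Lipschitz in $\tilde x^2$ on the closed right half-plane, so the solutions converge too. As in Step 1, the limiting solution has $|\arg\tilde x|<\pi/4$ for small ϱ > 0. Since $d\tilde V/d\varrho=-e^{i\alpha}\tilde x\tilde V$, the modulus $|\tilde V|$ decreases strictly from 1. Thus there is a fixed $k\in(0,1)$ such that, for every large σ, we have $|V|\le kr$ at some $r\ge\sigma/2$.

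While $|V|\le kr$, the identity $x^3/3=y-V$ gives $|x|\asymp r^{1/3}$ and $|3\beta-\pi/4|\le\arcsin k$. So β stays in a compact subset of $(-\pi/12,\pi/4)$, and

$$\operatorname{Re}(e^{i\alpha}x)\ge cr^{1/3},\qquad \operatorname{Re}(e^{i\alpha}/x)\ge cr^{-1/3}.$$

On the boundary $|V|=kr$, equation (14) gives $(|V|-kr)'\le2-ckr^{4/3}$. The inequality $|V|\le kr$ therefore persists down to a fixed value $r_*>0$. Since $t'=e^{i\alpha}/x$ always has nonnegative real part, the time elapsed on reaching $r_*$ has real part at least

$$c\int_{r_*}^{\sigma/2}r^{-1/3}\,dr\longrightarrow\infty.$$

At $r_*$, the value $x^2$ lies in a fixed compact subset of the right half-plane. By (13), the same is true on $0\le r\le r_*$. All remaining contributions to Φ are then bounded, by Step 2.

Hence $\operatorname{Re}\Phi(-3i/\sigma^2)\to\infty$. By conjugation, $\operatorname{Re}\Phi$ is also unbounded on the positive imaginary axis. It is real analytic there, so it cannot vanish on an interval. ∎

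### (v) The limit μ → 0: proof of Proposition 5

By the conclusion of (ii), it suffices to exclude analytic separatrices along a sequence μ → 0. Suppose such a sequence exists.

Normalize $e$ in (4) so that $e=\tfrac12(e^{it},ie^{it})+O(\mu)$. Then $\bar\eta/W=e^{-it}+O(\mu)$, while $p=-\sqrt2\cos3t+O(\mu)$ and $3T=\pi+O(\mu)$. Integrating (4) gives the leading terms $z+\frac\pi8(\sqrt{2\mu}\,\bar z^2-z^2\bar z)$. Replace $z$ by $-\sqrt{8/\pi}\,z$ and put $\delta=\sqrt{\pi\mu}/2$. On a fixed complex neighborhood of 0,

$$g_\delta^{\pm1}(z)=z\mp(\delta\bar z^2+z^2\bar z)+O\big(\|z\|^2(\delta+\|z\|)^2\big).\tag{15}$$

The limit $g_0$ is minus the time-π map of (10), with $(x,y)=\sqrt{8/\pi}\,(-X,Y)$.

Put $v=Y/X$ and $m=\delta+|X|$. For $|v|\le1/2$, the map $g_\delta$ reads

$$X_1=X-\delta X^2(1-v^2)-X^3(1+v^2)+O(|X|^2m^2),$$

$$v_1=v+\delta X(3v-v^3)+O(|X|m^2).$$

We use coordinates that work uniformly in δ:

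$$\zeta=\delta/X,\qquad s=\delta^{-2}\big(\zeta-\log(1+\zeta)\big),\qquad u=v(1+\zeta)^{-3}.$$

The Schwarz–Christoffel map $\zeta-\log(1+\zeta)$ takes the upper half-plane conformally onto $\{\operatorname{Im}>-\pi\}\setminus[0,\infty)$. By reflection, the inverse branch that is positive on the positive axis continues to $|\arg|<3\pi/2$ and omits 0 and −1. On $|\arg s|\le4\pi/3$ it satisfies $\zeta\sim\delta\sqrt{2s}$ as $\delta^2s\to0$, and $\zeta\sim\delta^2s$ as $\delta^2s\to\infty$. On this sector, uniformly in δ,

$$|X+\delta|\asymp m\asymp\max(\delta,|s|^{-1/2}),\qquad |X|m\asymp|s|^{-1},\qquad |1+\zeta|\asymp\max(1,\delta^2|s|).$$

We have $ds/dX=-1/(X^2(X+\delta))$, and the logarithmic derivative of $(1+\zeta)^{-3}$ in $X$ is $3\delta/(X(X+\delta))$. This factor cancels the term $3\delta Xv$, leaving

$$s_1=s+1+O(|v|^2+m),\qquad u_1=u+O\big(|1+\zeta|^{-3}|s|^{-1}(|v|^3+m)\big).$$

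The inverse map satisfies the same estimates with $s-1$ in place of $s+1$. Take

$$\rho(r)=\min\big(r^{-1/4},\ \delta^{1/2}(\delta^2r)^{-3}\big).$$

Then $\rho(|s|)\asymp m^{1/2}|1+\zeta|^{-3}$, so $|u|<20\rho$ implies $v=O(m^{1/2})$. The errors are $a=O(m)$ and $b=O(m^{1/2}\rho/|s|)$. For one large $R$ and all small δ, Lemma 6 therefore gives graphs for $g_\delta^{\pm1}$ over

$$\Pi^\pm=\{\pm\operatorname{Re}s+\operatorname{Im}s>R\}.$$

By (15), the assumed analytic separatrix, or one of its images under $H$, has slope $O(\delta)$ at the origin. Far out, the tubes contain $|v|\le c\delta^{1/2}$. By Lemma 6(b), both graphs agree with this separatrix far out, and hence with each other on $\Pi^+\cap\Pi^-$.

Let δ → 0 along a subsequence. We obtain invariant graphs for $g_0^{\pm1}$ that agree on the overlap, with $X=(2s)^{-1/2}$ and $v=O(|s|^{-1/4})$. Every large $s$ near the positive imaginary axis thus gives a full orbit of $g_0$ with $|s_n|\ge c(|s|+|n|)$ and $v_n\to0$ as $n\to\pm\infty$. In polar coordinates,

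$$w_n=\frac{3\pi s_n}{4(1+v_n^2)},\qquad \theta_n=\frac\pi2+\arctan v_n.$$

Flow each point back to θ = 0. By (11), this takes time $t_n=\theta_n+O(1/w_n)$ and ends at $\hat w_n=w_n+O(1)$. The map $g_0$ is the time-π flow followed by $\theta\mapsto\theta-\pi$. Therefore

$$\hat w_{n+1}=h(\hat w_n),\qquad \tau(\hat w_n)-\pi=t_n-t_{n+1}.$$

Since $t_n\to\pi/2$ in both directions, the sum telescopes to $\mathcal D(\hat w_0)=0$. But $\hat w_0$ is a nonconstant holomorphic function of $s$, so $\mathcal D\equiv0$. This contradicts Lemma 7. ∎

### (vi) Strange attractors: proof of Theorem 2

We use two published results. They concern one-parameter families of surface diffeomorphisms with a fixed saddle whose multipliers satisfy $0<\lambda_s<1<\lambda_u$. Both involve only a neighborhood of the saddle and its homoclinic orbit.

- **Takens [18].** Suppose the family is real analytic and $\log\lambda_s/\log\lambda_u$ is nonconstant. Suppose a stable and an unstable arc pass from disjoint to crossing through an isolated interior tangency. Then generically unfolding quadratic homoclinic tangencies occur at arbitrarily close parameters.
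- **Mora and Viana [19].** Near such a generic tangency with $\lambda_s\lambda_u<1$, strange attractors occur for a set of parameters of positive measure.

Take a regular point of Γ without an analytic separatrix. In the unfolding of (iii), fix a small ε and vary ν.

**A tangency.** The analytic function $\hat\nu_\varepsilon$ is nonconstant. It takes the same value at successive points of a heteroclinic orbit, and these are $O(\varepsilon)$ apart. It therefore has a strict interior local maximum. By (9), the arcs pass from disjoint to crossing there.

Take a thin neighborhood of the segment $Q_-Q_+$, and identify its ends by the power of $H$ that sends $Q_-$ to $Q_+$. Since $H$ commutes with $g$, the map $g$ descends near the resulting loop. The tangency becomes homoclinic to a fixed saddle, and return maps near it are iterates of $H$.

The divergence of (8) is 2ν. So the ratio of its saddle eigenvalues is nonconstant, and the same holds for $\log\lambda_s/\log\lambda_u$ when ε is small.

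**Dissipation.** The 1:3 normal form [11] writes $g$, up to $O(\|z\|^4)$, as the time-one map of

$$\dot z=\varepsilon(\nu+2i)z-\bar z^2+Az^2\bar z.$$

Let $A_0$ be the value of $A$ at resonance. After scaling, $g$ is within $O(\varepsilon^3)$ of the time-ε map of (8) with $\varepsilon A_0z^2\bar z$ added. The invariant arcs of the map and of this flow differ by $O(\varepsilon^2)$.

On $Y=-1$, the vertical component of this field is

$$-\nu-\varepsilon(X^2+1)(\operatorname{Re}A_0-X\operatorname{Im}A_0).$$

Integrating over $[-\sqrt3,\sqrt3]$, as in (9), gives $\hat\nu_\varepsilon=-2\varepsilon\operatorname{Re}A_0+O(\varepsilon^2)$. The divergence is $2\nu+4\varepsilon z\bar z\operatorname{Re}A_0$, and $z\bar z=4+O(\varepsilon)$ at the saddles. At the tangency, therefore,

$$\log(\lambda_s\lambda_u)=12\varepsilon^2\operatorname{Re}A_0+O(\varepsilon^3).$$

This formula also shows that $\operatorname{Re}A_0$ is independent of the normalizing coordinates. It is thus an analytic function on Γ.

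In the coordinates of (15), the quadratic coefficients of $H$ are $O(\delta)$. Normalization leaves the coefficient of $z^2\bar z$ equal to $-1+O(\delta)$, up to a positive scaling factor. Hence $\operatorname{Re}A_0<0$ for small μ, and the two cited theorems give strange attractors.

By analyticity, the zeros of $\operatorname{Re}A_0$ on Γ are isolated. Where it is negative, the argument applies to $g$. Where it is positive, it applies to $g^{-1}$, which corresponds to −μ. Together with Propositions 3 and 5, this proves Theorem 2. ∎
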